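\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\def\nin{\noindent}
\def\bsk{\bigskip}
\def\FF{\mathbb F}

\title{Ideal secret sharing cannot always be made linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A secret sharing scheme is ideal if no share is longer than the secret. We prove that there is an access structure which has an ideal scheme but no ideal multilinear one. This answers a question asked by Simonis and Ashikhmin [{\em Des.\ Codes Cryptogr.\/}] in 1998: the matroid of an almost affine code need not be multilinear. Our matroids have rank 3, and they cannot even be approximated by subspace arrangements. It also follows that infinitely many excluded minors for multilinearity are entropic.

The proof uses a sequence of matroids $M_n$ that have no representation over any nonzero ring, although their restrictions to $n$ points are linear. The obstruction is a parity argument which applies to linear forms but not to square roots of quadratic forms.
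\end{abstract}

\section{Introduction}\label{s:intro}

Secrets are usually shared by means of linear algebra. For example, one may give a random vector $r$ to one person and the vector $r+x$ to another. Together they know $x$, while neither knows anything about $x$ alone.

An {\it access structure} is an upward closed family of subsets of a finite set of participants. Its members are called {\it qualified}, and we assume that each participant belongs to a minimal qualified set. A {\it scheme} for it consists of jointly distributed finite random variables: a nonconstant secret, and a share for each participant. The shares of a qualified set must determine the secret, and the shares of any other set must be independent of it. The scheme is {\it ideal} if no share has larger entropy than the secret. It is {\it multilinear} if all its variables are vector-valued linear functions of one uniformly distributed vector over a finite field.

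Ideal schemes are governed by matroids.\footnote{For matroid terminology see \cite{Ox}. We mostly need simple matroids of rank 3. These are finite sets of points with lines, two of which meet in at most one point; the bases are the non-collinear triples. We list only the lines with at least three points.} Let $M$ be a matroid on a set $E$, with rank function $r$. A {\it partition representation} of $M$ consists of nonempty finite sets $\Omega,X$ with $|X|\ge2$ and maps $\varphi_e:\Omega\to X$, $e\in E$, such that for every $S\subseteq E$
$$(\varphi_e)_{e\in S}\quad\mbox{takes exactly $|X|^{r(S)}$ values, each equally often.}$$
A matroid with such a representation is called {\it entropic}.\footnote{Other names are secret-sharing, partition representable, and almost affinely representable matroid; see \cite{Se,Ma99,SA}. The range of $(\varphi_e)_{e\in E}$ is an almost affine code.} It is {\it multilinear} if $\Omega,X$ can be chosen to be vector spaces and the $\varphi_e$ linear maps. It is {\it linear} if, in addition, $\dim X=1$. The {\it port} of $M$ at $e_0\in E$ is the family of those $S\subseteq E-\{e_0\}$ for which $r(S\cup\{e_0\})=r(S)$.

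\bsk
\nin{\bf Theorem A} (Brickell and Davenport \cite{BD}).
{\it The access structures that have an ideal scheme are the ports of the connected entropic matroids.}
\bsk

Not every matroid is entropic, as Seymour \cite{Se} showed. On the other hand, there are more entropic matroids than linear ones.

\bsk
\nin{\bf Theorem B} (Simonis and Ashikhmin \cite{SA}).
{\it The non-Pappus matroid is multilinear, although it is not linear.}
\bsk

This example still comes from linear algebra, and its authors asked whether that is always so.

\bsk
\nin{\bf Problem C} (\cite{SA}). Is every entropic matroid multilinear?
\bsk

Equivalently, can each ideal scheme be replaced by an ideal multilinear scheme for the same access structure? We prove that this cannot be done, not even approximately.

\begin{theorem}\label{t:share}
There are an access structure with an ideal scheme and a number $\delta>0$ such that, in every multilinear scheme for this access structure, some share has at least $1+\delta$ times the entropy of the secret.
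\end{theorem}

The classes in Problem C are studied in, e.g., \cite{Ma99,PZ,BBPT,BBFP,KY}. To our knowledge the problem has remained open. Linear methods are known to be insufficient when the rank function is not required to be a matroid. See Beimel and Ishai \cite{BI} for non-ideal schemes, Dougherty, Freiling and Zeger \cite{DFZ} for network codes, and Kiss and P\'alfy \cite{KP} for lattices of normal subgroups. There are also non-multilinear matroids that are limits of normalized entropy functions, see Mat\'u\v s \cite{Ma07}. For exact representations of matroids, the known results pointed the other way. Ideal schemes given by group homomorphisms can be made multilinear \cite{JK}, and K\"uhne and Yashfe \cite{KY} extract linear representations of groups from arbitrary partition representations of Dowling-type geometries.

In the language of matroids, our answer to Problem C is the following.

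\begin{theorem}\label{t:minor}
There are infinitely many entropic matroids of rank $3$ that are not multilinear, while all their proper minors are multilinear.
\end{theorem}

We derive both theorems from Theorem \ref{t:main} below. Let $R$ be an associative ring with $1\ne0$. A {\it representation over $R$} of a simple matroid of rank 3 assigns a row in $R^3$ to each point, subject to two conditions. The rows of a basis form a basis of the left module $R^3$. In a collinear triple, each row is a left linear combination of the other two.

\begin{theorem}\label{t:main}
For each natural number $n$ there is a simple connected matroid $M_n$ of rank $3$ for which the following hold.

\medskip\nin{\bf (i)}\quad $M_n$ has no representation over any ring with $1\ne0$.

\medskip\nin{\bf (ii)}\quad Every restriction of $M_n$ to at most $n$ points is linear.

\medskip\nin{\bf (iii)}\quad $M_n$ is entropic. It has a partition representation with $|X|=2^{10m}$ for every sufficiently large $m$.
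\end{theorem}

Let us see how Theorem \ref{t:minor} follows. Suppose that $M_n$ is multilinear. Factor out the common kernel of the $\varphi_e$, and identify $\Omega$ with $X^3$ by means of a basis of $M_n$. Each $\varphi_e$ becomes a row of three endomorphisms of $X$, and these rows form a representation over ${\rm End}(X)$, contrary to (i). So we may take a minimal non-multilinear restriction of $M_n$. It is entropic by (iii), and it has more than $n$ points by (ii). Its rank is 3, because matroids of rank at most 2 are linear. Each of its proper minors is a proper restriction or has rank at most 2, and hence is multilinear.

Property (ii) is modelled on the work of Andr\'eka, N\'emeti and Tuza \cite{ANT} on polyadic algebras, and our proof resembles theirs in outline. A finite geometry fixes the shape of any representation, one local change is made that conflicts with a parity argument, and the pigeonhole principle hides the change from small substructures.

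Sections \ref{s:core} and \ref{s:more} contain the construction of $M_n$. Properties (i), (ii) and (iii) are proved in Sections \ref{s:non}, \ref{s:small} and \ref{s:part}, respectively. In Section \ref{s:gap} we show that $M_n$ is not a limit of subspace arrangements, and we deduce Theorem \ref{t:share}. Section \ref{s:con} discusses the sources of the construction and states two problems.

\section{The construction of the core}\label{s:core}

All the $M_n$ contain the same configuration of sixteen points, which we describe first. Points will be rows of length 3 whose entries are polynomials over $\FF_2$. Unless $\FF_2$ is mentioned, linear dependence is meant over the field of rational functions. We regard a row $u$ as a linear form, so $u(b)=u_1b_1+u_2b_2+u_3b_3$. Elements $b\in\FF_2^3$ are written as words $b_1b_2b_3$.

\bsk
\nin{\bf Step 1.}\quad The seven nonzero rows with entries in $\FF_2$ are the {\it Fano points}. For each nonzero $b\in\FF_2^3$, three of them vanish at $b$. These triples are the lines of the Fano plane.

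\bsk
\nin{\bf Step 2.}\quad Take six indeterminates $m_{ij}=m_{ji}$, $1\le i,j\le3$, and let $\beta(c,b)=\sum_{i,j}m_{ij}c_ib_j$ for $b,c\in\FF_2^3$. A change of basis in $\FF_2^3$ amounts to an invertible linear substitution of the $m_{ij}$. In particular, $\beta(c,b)\ne0$ whenever $b,c\ne0$. The map $b\mapsto\beta(b,b)$ is additive, so it is given by the row $(m_{11},m_{22},m_{33})$. Let $U$ be the $\FF_2$-space of the rows $u_{\varepsilon,d}$ defined by
$$u_{\varepsilon,d}(b)=\beta(\varepsilon b+d,b)\qquad(\varepsilon\in\FF_2,\ \ d,b\in\FF_2^3).$$
This row is zero only when $\varepsilon=0$ and $d=0$, so $U$ has dimension 4.

\bsk
\nin{\bf Step 3.}\quad Put $g_b=u_{1,b}$ for $b\ne0$, and let
$$p_0=u_{0,011},\qquad p_1=g_{111},\qquad p_2=u_{0,100},\qquad p_3=g_{110}.$$
The {\it core} consists of the seven Fano points, the seven rows $g_b$, and $p_0,p_2$. The rows $p_0,\dots,p_3$ form an $\FF_2$-basis of $U$, and
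\begin{equation}\label{e:table}
\begin{gathered}
g_{100}=p_0+p_1,\quad g_{011}=p_1+p_2,\quad g_{010}=p_2+p_3,\quad g_{101}=p_3+p_0,\\
g_{001}=p_0+p_2+p_3.
\end{gathered}
\end{equation}
Note that $p_0+p_2=u_{0,111}$ and $p_1+p_3=u_{0,001}$ are not in the core.

\begin{lemma}\label{l:core}
\ \begin{description}
\item[(a)] If $u\in U$ and $b\in\FF_2^3$ are nonzero, then $u(b)=0$ exactly when $u=g_b$.
\item[(b)] Two distinct nonzero elements of $U$ and a Fano point are always independent.
\item[(c)] Three $\FF_2$-independent elements of $U$ are independent.
\end{description}
\end{lemma}

\begin{proof}
We have $u_{\varepsilon,d}(b)=0$ exactly when $d=\varepsilon b$. This gives (a).

For (b), let $u,u'$ be the elements of $U$, and let $b,b'\in\FF_2^3$ span the kernel of the Fano point. If the three rows are dependent, then the matrix
$$\begin{pmatrix}u(b)&u(b')\\ u'(b)&u'(b')\end{pmatrix}$$
is singular. Its entries are linear forms in the $m_{ij}$ over $\FF_2$. If one entry is zero, then a whole row or column is zero. If no entry is zero, then unique factorization shows that the two rows or the two columns are equal. Hence either one of $u,u',u+u'$ vanishes at both $b$ and $b'$, or $u$ and $u'$ both vanish at one of $b,b',b+b'$. Both cases contradict (a).

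In (c), the determinant depends only on the $\FF_2$-span of the three rows. If $\varepsilon=0$ throughout this span, the determinant is
$$D=\det(m_{ij})=m_{11}m_{22}m_{33}+m_{11}m_{23}^2+m_{22}m_{13}^2+m_{33}m_{12}^2\ne0 .$$
Otherwise, after a change of basis in $\FF_2^3$, the span is generated by $u_{0,010}$, $u_{0,001}$ and one of $u_{1,000}$, $u_{1,100}$. The determinant is then $D'$ or $D'+D$, where
$$D'=\det\begin{pmatrix}m_{11}&m_{22}&m_{33}\\ m_{12}&m_{22}&m_{23}\\ m_{13}&m_{23}&m_{33}\end{pmatrix}.$$
The monomial $m_{22}m_{23}m_{13}$ occurs in $D'$ and not in $D$, so neither is zero.
\end{proof}

If three core points in $U$ have sum zero, then two of them are of the form $g_b$ and the third is $p_0$ or $p_2$. Thus, by Lemma \ref{l:core}, the lines of the core are the four triples $\{p_i,p_{i+1},p_i+p_{i+1}\}$, with indices modulo 4, and the following sets.
\begin{description}
\item[(L1)] For each $b\ne0$, the point $g_b$ together with the three Fano points that vanish at $b$.
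\item[(L2)] $\{p_0,g_{010},g_{001}\}$ and $\{p_2,g_{101},g_{001}\}$.
\end{description}

\section{More points and more lines}\label{s:more}

We regard $p_0p_1p_2p_3$ as a 4-cycle, and extend it to a simple graph $\Gamma$ that encodes a group presentation. The vertices and edges of $\Gamma$ will be points of $M_n$.

Fix $n$, and write $[x,y]=xyx^{-1}y^{-1}$. The {\it letters} of the presentation are $w_i$ for $1\le i\le9$, $y_{ij}$ for $1\le j<i\le10$, and $z_0,\dots,z_{n+1}$. The {\it relations} are the following.
\begin{description}
\item[(R1)] $y_{10,j+1}=[y_{10,j},w_j]$\quad for $1\le j\le8$.
\item[(R2)] $y_{ij}=[w_i,y_{i+1,j}]$\quad for $1\le j<i\le9$.
\item[(R3)] $z_0=[w_1,y_{21}][w_3,y_{43}][w_5,y_{65}][w_7,y_{87}][w_9,y_{10,9}]$.
\item[(R4)] $z_{l+1}=z_l$\quad for $0\le l\le n$.
\end{description}
Reading the relations in this order, we see that for any solution in a group
\begin{equation}\label{e:kill}
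y_{10,1}=1\quad\mbox{implies}\quad z_{n+1}=1 .
\end{equation}

Each letter gets an oriented cycle starting at $p_0$, called its {\it loop}. The loop of $y_{10,1}$ is $p_0p_1p_2p_3$. The loop of $z_{n+1}$ is a triangle $\Delta$. All the other loops are 4-cycles. Distinct loops have only $p_0$ in common.

Write each relation $x=x'$ as the word $x^{-1}x'$. Following the loops of its letters, backwards for inverses, we get a closed walk $v_0,v_1,\dots,v_k=v_0$ with $k\ge4$. We {\it fill} the relation by adding new vertices $c,c_0,\dots,c_{k-1}$ and the edges
$$c_iv_i,\qquad c_iv_{i+1},\qquad c_ic_{i+1},\qquad cc_i\qquad(0\le i<k),$$
where $c_k=c_0$. Different relations get different new vertices. This defines $\Gamma$. Note that $p_0p_2$ and $p_1p_3$ are not edges.

A {\it gain function} assigns an element $\gamma(u,v)$ of a group to each ordered pair of adjacent vertices, so that $\gamma(v,u)=\gamma(u,v)^{-1}$. The gain of a walk is the product of the gains of its steps. A triangle is {\it balanced} if its gain is 1.

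\begin{lemma}\label{l:gain}
\ \begin{description}
\item[(a)] If a gain function balances all triangles other than $\Delta$, then the gains of the loops satisfy the relations.
\item[(b)] Every solution of the relations in a group arises in this way. The gain function can be chosen so that on each loop only the first edge may have gain different from $1$, and so that the gain of each edge lies in the subgroup generated by the values of the letters of a single relation.
\end{description}
The construction in {\rm (b)} also works if a relation and its filling are omitted.
\end{lemma}

\begin{proof}
Consider one filling, and write $\gamma_i=\gamma(v_i,v_{i+1})$.

For (a), put $\pi_i=\gamma(c,c_i)\gamma(c_i,v_i)$. The triangles $c_iv_iv_{i+1}$, $c_ic_{i+1}v_{i+1}$ and $cc_ic_{i+1}$ give $\gamma_i=\pi_i^{-1}\pi_{i+1}$. Hence $\gamma_0\cdots\gamma_{k-1}=1$.

For (b), give the first edge of each loop the value of its letter, and give its other edges the gain 1. Then $\gamma_0\cdots\gamma_{k-1}=1$ in each filling. Put
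$$\gamma(c_i,v_i)=1,\qquad \gamma(c_i,v_{i+1})=\gamma(c_i,c_{i+1})=\gamma_i,\qquad \gamma(c,c_i)=\gamma_0\cdots\gamma_{i-1}.$$
The three kinds of triangle listed above are balanced. Since $k\ge4$, the only other triangle that a filling could create is $c_ic_{i+1}v_i$ with $v_i=v_{i+2}$. Its gain would be $\gamma_i\gamma_{i+1}=1$. The only triangle in the union of the loops is $\Delta$. Each filling was treated separately, which gives the last statement.
\end{proof}

Call the vertices other than $p_0,\dots,p_3$ {\it free}. Identify each free vertex with a row of three new indeterminates, and each edge $uv$ with the row $u+v$. By (\ref{e:table}), the edges of the loop $p_0p_1p_2p_3$ are core points. Let $E$ consist of the core and all the vertices and edges of $\Gamma$. There are two evident kinds of dependent triples.
\begin{description}
\item[(L3)] $\{u,v,u+v\}$ for each edge $uv$.
\item[(L4)] $\{u+v,v+w,w+u\}$ for each triangle $uvw$.
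\end{description}

\begin{lemma}\label{l:lines}
Three distinct points of $E$ are dependent exactly when they lie in one of the sets {\rm (L1)--(L4)}.
\end{lemma}

\begin{proof}
For three core points we know this already. So assume that at least one of the points is outside the core. Each point outside the core is the sum of an element of $U$ and of one or two free vertices. Call the latter sum its {\it free part}, and let core points have free part 0.

Suppose first that the three points have sum zero. Then at most one of them is in the core. If one is, then it is the sum of two distinct members of $\{0,p_0,\dots,p_3\}$. It is neither $p_0+p_2$ nor $p_1+p_3$, so it is a vertex or an edge of $\Gamma$. Thus all three points are vertices or edges. The vertices are $\FF_2$-independent, so the triple is of type (L3) or (L4).

Suppose now that the sum is not zero. Then the $\FF_2$-span $W$ of the points has dimension 3. Let $W_0$ consist of its elements with free part 0. This space has dimension at most 2. It is spanned by the core points of the triple and by some sums of its other points, and these sums lie in $U$. So $W_0$ has an $\FF_2$-basis made of Fano points and elements of $U$. Two distinct nonzero rows of these kinds are independent: this is clear for two Fano points, and follows from Lemma \ref{l:core}(b) otherwise.

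Extend this basis to an $\FF_2$-basis of $W$. The added rows have $\FF_2$-independent free parts, so by substituting for the free vertices we can make them arbitrary rows over $\FF_2(m_{ij})$. Hence the determinant is not identically zero.
\end{proof}

Two of the sets (L1)--(L4) have at most one point in common. So they are the lines of a simple linear matroid on $E$. We now make a single change:
\begin{quote}
$M_n$ is the matroid on $E$ whose lines are the sets (L1)--(L4), {\it except} for the set of the three edges of $\Delta$.
\end{quote}
Thus the edges of $\Delta$ form a basis of $M_n$. The matroid is connected, because it is simple and is spanned by its Fano plane. By Lemma \ref{l:lines}, the three vertices of any triangle form a basis.

We shall use the following form of Menelaus' theorem three times. Let $x_u,x_v,x_w$ belong to a left module over a ring in which $2=0$. Let the gains be units of this ring, and write $x_{uv}=x_u+\gamma(u,v)x_v$. Then $x_{vu}=\gamma(v,u)x_{uv}$, and
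\begin{equation}\label{e:men}
x_{uv}+\gamma(u,v)x_{vw}+\gamma(u,v)\gamma(v,w)x_{wu}
=\bigl(1+\gamma(u,v)\gamma(v,w)\gamma(w,u)\bigr)x_u .
\end{equation}

\section{Nonrepresentability of $M_n$ over rings}\label{s:non}

In this section we prove Theorem \ref{t:main}(i). Assume that $\rho:E\to R^3$ is a representation of $M_n$. The idea is that $\rho$ defines a gain function, and the core forces the loop $p_0p_1p_2p_3$ to have gain 1.

Any row may be multiplied on the left by a unit. If a row can replace a member of a basis of $R^3$, then its coefficient at that member is a unit, since the transition matrix is invertible. In particular, the two coefficients that express one row of a collinear triple by the other two are units.

We begin with the Fano points. Choose coordinates and rescale so that $100$, $010$, $001$, $111$ are represented by $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$. The point $110$ is collinear with $100,010$ and also with $111,001$. So we may take its row to be $(1,1,0)$, and similarly for $101$ and $011$. These three points are collinear, which gives $2=0$ in $R$. Each Fano point is now represented by itself, and (L1) gives
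\begin{equation}\label{e:vanish}
\rho(g_b)(b)=0\qquad\mbox{for all nonzero }b\in\FF_2^3 .
\end{equation}

By (L3), the row of an edge $uv$ is a unit multiple of $\rho(u)+\eta(u,v)\rho(v)$ for a unique unit $\eta(u,v)$. Clearly $\eta$ is a gain function.

\begin{lemma}\label{l:hole}
The loop $p_0p_1p_2p_3$ has gain $1$ under $\eta$.
\end{lemma}

\begin{proof}
Let $h$ be this gain, and write $\rho_i=\rho(p_i)$. Rescaling $\rho_3,\rho_2,\rho_1$ in turn does not change $h$. So we may assume that the rows of $g_{101},g_{010},g_{011},g_{100}$ are
$$\rho_3+\rho_0,\qquad \rho_2+\rho_3,\qquad \rho_1+\rho_2,\qquad \rho_0+h\rho_1 .$$
By (L2), the row of $g_{001}$ is a combination of $\rho_0$ and $\rho_2+\rho_3$, and also of $\rho_2$ and $\rho_3+\rho_0$. Since $\rho_0,\rho_2,\rho_3$ is a basis, we may take this row to be $\rho_0+\rho_2+\rho_3$. Now (\ref{e:vanish}) says that the following seven elements are zero:
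$$\begin{gathered}
(\rho_0+h\rho_1)(100),\quad(\rho_1+\rho_2)(011),\quad(\rho_2+\rho_3)(010),\quad(\rho_3+\rho_0)(101),\\
\rho_1(111),\qquad\rho_3(110),\qquad(\rho_0+\rho_2+\rho_3)(001).
\end{gathered}$$
Add them up. The terms with $\rho_0$, $\rho_2$ and $\rho_3$ cancel, because
$$100+101+001=011+010+001=010+101+110+001=0$$
in $\FF_2^3$. What remains is $(h+1)\rho_1(100)=0$. The point $p_1$ forms a basis with the Fano points $010$ and $001$, so $\rho_1(100)$ is a unit. Hence $h=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
Let $uvw$ be a triangle other than $\Delta$. Its edges are collinear, so for some $\lambda,\mu\in R$
$$\rho(w)+\eta(w,u)\rho(u)=\lambda\bigl(\rho(u)+\eta(u,v)\rho(v)\bigr)+\mu\bigl(\rho(v)+\eta(v,w)\rho(w)\bigr).$$
Its vertices form a basis, so $\lambda=\eta(w,u)$, $\mu=\lambda\eta(u,v)$ and $\mu\eta(v,w)=1$. Thus the triangle is balanced. By Lemma \ref{l:gain}(a), the gains of the loops satisfy the relations. By Lemma \ref{l:hole} and (\ref{e:kill}), the triangle $\Delta$ is balanced, too. But then (\ref{e:men}) is a nontrivial linear relation among the rows of its edges. This is a contradiction, since these edges form a basis of $M_n$.
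\end{proof}

\section{Linear restrictions of $M_n$}\label{s:small}

Here we prove Theorem \ref{t:main}(ii). Let $S\subseteq E$ have at most $n$ points. There are $n+1$ relations of type (R4), and their fillings add pairwise disjoint sets of points. So $S$ contains no point added by the filling of some relation $z_{l+1}=z_l$. Omit this relation and its filling.

Let $t$ be a new indeterminate. Give the value $t$ to $z_{l+1},\dots,z_{n+1}$ and the value 1 to all the other letters. The remaining relations hold, so Lemma \ref{l:gain}(b) provides a gain function $\gamma$ whose values are powers of $t$. Orient the edges arbitrarily, and replace the row $u+v$ of each edge by $u+\gamma(u,v)v$. This does not change the core.

The remaining lines of $M_n$ are still dependent, by (\ref{e:men}) in the case of (L4). The edges of $\Delta$ are now independent, again by (\ref{e:men}), because $\Delta$ has gain $t\ne1$. Any other remaining basis of $M_n$ has a determinant that is nonzero at $t=1$, by Lemma \ref{l:lines}. Finally, give the indeterminates values in a large finite field of characteristic 2 so that $t$ and all these determinants stay nonzero. We get a linear representation of a restriction of $M_n$ that contains $S$.

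\section{Representing $M_n$ by partitions}\label{s:part}

In this section we prove Theorem \ref{t:main}(iii). The alphabet will be $X=F^{10}$ for a finite field $F$. Each $\varphi_e$ will be a linear map plus a nonlinear correction. For a core point the correction reads only first coordinates and changes only the tenth. This lets the loop $p_0p_1p_2p_3$ have a gain different from 1. The relations then turn this gain into the gain needed on $\Delta$.

We choose the gains first. Let $s$ be a new indeterminate, let $e_1,\dots,e_{10}$ be the unit columns, and let $E_{ij}$ be the $10\times10$ matrix units. Let $X_j$ be the span of $e_{j+1},\dots,e_{10}$.

\begin{lemma}\label{l:mat}
There is a gain function $\gamma$ on $\Gamma$, with values in $SL_{10}(\FF_2[s])$, that has the following properties.
\begin{description}
\item[(g1)] Each gain becomes the identity matrix $I$ at $s=0$.
\item[(g2)] $\gamma(p_0,p_1)=I+sE_{10,1}$, and the other edges of $p_0p_1p_2p_3$ have gain $I$.
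\item[(g3)] All triangles other than $\Delta$ are balanced. The gain $Z$ of $\Delta$ satisfies $\det(I+Z)\ne0$.
\item[(g4)] For any three edges there is $j\in\{2,4,6,8\}$ such that their gains all map $X_j$ into itself.
\end{description}
\end{lemma}

\begin{proof}
Put $w_i=I+sE_{i,i+1}$ and $y_{ij}=I+s^{10-i+j}E_{ij}$. If $A^2=B^2=BA=0$, then $[I+A,I+B]=I+AB$. This gives (R1) and (R2). Let every $z_l$ be the matrix $Z$ defined by the right side of (R3), and apply Lemma \ref{l:gain}(b). Properties (g1), (g2) and the first half of (g3) are immediate.

The matrix $Z$ is block diagonal. It has five blocks, each equal to $C^2$, where
$$C=\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ s^9&1\end{pmatrix}=\begin{pmatrix}1+s^{10}&s\\ s^9&1\end{pmatrix}.$$
Since $I+C^2=(I+C)^2$ and $\det(I+C)=s^{10}$, we have $\det(I+Z)=s^{100}$.

The matrices $y_{ik}$ and $Z$ preserve all four spaces $X_2,X_4,X_6,X_8$. The matrix $w_i$ preserves $X_j$ unless $i=j$. At most one letter $w_i$ with even $i$ occurs in any relation. So, by Lemma \ref{l:gain}(b), the gain of an edge fails to preserve at most one of the four spaces. Three edges exclude at most three of them, and (g4) follows.
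\end{proof}

Next come the linear parts. Fix an orientation of each edge outside the core. For $a=(a_1,a_2,a_3)\in X^3$ and a row $u$, write $\hat u(a)=u_1a_1+u_2a_2+u_3a_3$. Define
$$\Lambda_e=\begin{cases}\hat e&\mbox{if $e$ is a core point or a free vertex,}\\
\hat u+\gamma(u,v)\hat v&\mbox{if $e$ is an edge $uv$ outside the core.}\end{cases}$$
For a basis $B$ of $M_n$, the map $\Lambda_B=(\Lambda_e)_{e\in B}$ is given by a $30\times30$ matrix of polynomials over $\FF_2$. We claim that its determinant is not zero. If $B$ is not the edge set of $\Delta$, put $s=0$. By (g1) we get the tenth power of the determinant of the three rows in $B$, and Lemma \ref{l:lines} applies. If $B$ is the edge set of $\Delta=p_0vw$, work over the field of rational functions. By (\ref{e:men}) and (g3), $\Lambda_B(a)=0$ implies $\hat p_0(a)=0$. Then also $\hat v(a)=\hat w(a)=0$, and so $a=0$.

Let $F=\FF_{2^m}$, where $2^m$ exceeds the degree of the product of these determinants. Give all the indeterminates, including $s$, values in $F$ at which the product is not zero. From now on $X=F^{10}$ and $\Omega=X^3$, and
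\begin{equation}\label{e:inv}
\Lambda_B:X^3\to X^3\quad\mbox{is bijective for each basis $B$ of $M_n$.}
\end{equation}

The corrections come from the following lemma.

\begin{lemma}\label{l:root}
There are functions $q_b:F^3\to F$, for $0\ne b\in\FF_2^3$, such that $q_b(x)$ depends only on the values at $x$ of the Fano points vanishing at $b$, and
\begin{equation}\label{e:q}
\sum_{b:\,b_1=1}q_b(x)=p_1(x),\qquad\sum_{b:\,b_2=1}q_b(x)=0,\qquad\sum_{b:\,b_3=1}q_b(x)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Taking square roots is an additive bijection of $F$. Let $f,f'$ be two of the three Fano points that vanish at $b$, and put
$$N_b(x)=\sqrt{f(x)^2+f(x)f'(x)+f'(x)^2}.$$
This does not depend on the choice of $f,f'$. With $\sigma=x_1^2+x_2^2+x_3^2$ we have
\begin{align*}
N_{100}^2&=x_2^2+x_3^2+x_2x_3,&N_{110}^2&=\sigma+x_1x_3+x_2x_3,\\
N_{101}^2&=\sigma+x_1x_2+x_2x_3,&N_{111}^2&=\sigma+x_1x_2+x_1x_3+x_2x_3 .
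\end{align*}
The sum of these four is $x_1^2$. By symmetry,
\begin{equation}\label{e:N}
\sum_{b:\,b_i=1}N_b(x)=x_i\qquad\mbox{for }i=1,2,3 .
\end{equation}

Let $\kappa=p_1(100)$. Let $H$ be the $3\times3$ matrix obtained from $\kappa I$ by adding $p_1$ to its first row. Its trace is $3\kappa+\kappa=0$. Consider the matrices $b\lambda$, where $b\in\FF_2^3$ is a nonzero column and $\lambda$ is a row over $F$ with $\lambda(b)=0$. They include all multiples of the off-diagonal matrix units. They also include all multiples of $bb^{\top}$ when $b$ has exactly two entries 1. So their sums give all matrices of trace 0, and we may write $H=\sum_bb\lambda_b$ with $\lambda_b(b)=0$.

Put $q_b=\kappa N_b+\lambda_b$. The row $\lambda_b$ is a linear combination of the Fano points that vanish at $b$, so $q_b$ depends only on these. The $i$th row of $H$ is $\sum_{b_i=1}\lambda_b$. Together with (\ref{e:N}) this gives (\ref{e:q}).
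\end{proof}

We attach a function $Q_e:F^3\to F$ to each core point and each free vertex. Let $Q_e=0$ for the Fano points and the free vertices, and let
$$Q_{g_b}=q_b,\qquad Q_{p_0}=q_{110}+q_{101},\qquad Q_{p_2}=q_{110}+q_{010}.$$
For $a\in\Omega$, let $\bar a\in F^3$ consist of the first coordinates of $a_1,a_2,a_3$. Define
$$\varphi_e(a)=\begin{cases}\hat e(a)+sQ_e(\bar a)\,e_{10}&\mbox{if $e$ is a core point or a free vertex,}\\
\varphi_u(a)+\gamma(u,v)\varphi_v(a)&\mbox{if $e$ is an edge $uv$ outside the core.}\end{cases}$$

\begin{lemma}\label{l:dep}
Each line of $M_n$ has two points whose maps $\varphi_e$ determine the maps of its other points.
\end{lemma}

\begin{proof}
Consider a line of type (L1), and let $f,f'$ be two of its Fano points. Both $\hat g_b(a)$ and $q_b(\bar a)$ are determined by $\hat f(a)$ and $\hat f'(a)$. Hence so are $\varphi_{g_b}(a)$ and $\varphi_{f+f'}(a)$.

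Recall that $Q_{p_1}=q_{111}$ and $Q_{p_3}=q_{110}$. The definitions and (\ref{e:q}) give
$$\begin{gathered}
Q_{p_0}+Q_{p_1}=q_{100}+p_1,\quad Q_{p_1}+Q_{p_2}=q_{011},\quad Q_{p_2}+Q_{p_3}=q_{010},\\
Q_{p_3}+Q_{p_0}=q_{101},\qquad Q_{p_0}+Q_{p_2}+Q_{p_3}=q_{001}.
\end{gathered}$$
The last equation uses the sum of the second and third equations in (\ref{e:q}). Thus the maps $\varphi_e$ satisfy all the equations (\ref{e:table}) except the first. In particular, the lines (L2) are as required. The first coordinate of $\varphi_{p_1}(a)$ is $p_1(\bar a)$, so in place of the first equation we have
$$\varphi_{g_{100}}=\varphi_{p_0}+(I+sE_{10,1})\varphi_{p_1}.$$

By (g2), the formula $\varphi_{u+v}=\varphi_u+\gamma(u,v)\varphi_v$ therefore holds for every edge of $\Gamma$, suitably oriented. This settles (L3). For a triangle other than $\Delta$, (g3) and (\ref{e:men}) express the map of one edge by those of the other two. This settles (L4).
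\end{proof}

\begin{lemma}\label{l:ind}
For each basis $B$ of $M_n$, the map $\varphi_B=(\varphi_e)_{e\in B}$ is a bijection from $\Omega$ to $X^3$.
\end{lemma}

\begin{proof}
At most three edge gains occur in the definition of $\varphi_B$. By (g4), they all preserve some $X_j$ with $2\le j\le8$. Then $\Lambda_B$ maps $X_j^3$ into itself, and by (\ref{e:inv}) so does its inverse. Since $e_{10}\in X_j$, we also have
$$\varphi_B(a)=\Lambda_B(a)+\nu(\bar a)\qquad\mbox{for some function }\nu:F^3\to X_j^3 .$$
Assume $\varphi_B(a)=\varphi_B(a')$. Then $\Lambda_B(a-a')\in X_j^3$, and so $a-a'\in X_j^3$. In particular $a$ and $a'$ have the same first coordinates, and the two corrections are equal. Therefore $\Lambda_B(a-a')=0$, that is, $a=a'$. An injective map from $X^3$ to itself is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(iii)]
Let $S\subseteq E$, and write $\varphi_S=(\varphi_e)_{e\in S}$. If $S$ is independent, extend it to a basis. By Lemma \ref{l:ind}, $\varphi_S$ takes each value in $X^S$ equally often. If $S$ has rank 3, then $\varphi_S$ is injective, so it takes $|X|^3$ values once each. In the remaining case $S$ is a subset of a line and has at least three points. By Lemma \ref{l:dep}, $\varphi_S$ takes at most $|X|^2$ values. Two points of $S$ already give $|X|^2$ values, each equally often. So these two determine $\varphi_S$, and the same is true of $\varphi_S$.
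\end{proof}

\section{On the distance between entropic and multilinear matroids}\label{s:gap}

A matroid $(E,r)$ is {\it almost multilinear} if there are finite-dimensional vector spaces $V_k$ over fields $F_k$, subspaces $V_{k,e}\subseteq V_k$ for $e\in E$, and numbers $d_k>0$ such that
$$\lim_{k\to\infty}\frac1{d_k}\dim\sum_{e\in S}V_{k,e}=r(S)\qquad\mbox{for all }S\subseteq E .$$
We allowed arbitrary rings in Theorem \ref{t:main}(i) for the sake of the next result.

\begin{theorem}\label{t:almost}
The entropic matroids $M_n$ are not almost multilinear.
\end{theorem}

\begin{proof}
Assume that there are such spaces for $M_n$. Passing to direct powers and rounding, we may assume that the $d_k$ are integers that tend to infinity. We may also assume $V_k=\sum_eV_{k,e}$. Map $V_k$ linearly into $F_k^{3d_k}$ with a kernel of dimension $o(d_k)$. Choose a $d_k\times3d_k$ matrix $A_{k,e}$ whose rows span a subspace of codimension $o(d_k)$ in the image of $V_{k,e}$. Stacking the $A_{k,e}$ for $e\in S$ gives a matrix of rank $r(S)d_k+o(d_k)$.

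Let $R$ be the ring of all sequences of $d_k\times d_k$ matrices over $F_k$, modulo the ideal of the sequences of rank $o(d_k)$. Then $1\ne0$ in $R$, and each sequence $(A_{k,e})_k$ gives a row in $R^3$. The stacked matrix of a basis differs from an invertible matrix by one of rank $o(d_k)$, so it is invertible over $R$. In a collinear triple, the row space of any two of the matrices has codimension $o(d_k)$ in that of all three. So the third matrix is a left linear combination of the other two, up to rank $o(d_k)$. We have represented $M_n$ over $R$, contrary to Theorem \ref{t:main}(i).
\end{proof}

To return to secret sharing, we use the polymatroid form of the theorem of Brickell and Davenport, see \cite{MP,Cs}.\footnote{It includes Lehman's theorem that a connected matroid is determined by any of its ports, see \cite{Ox}.}

\bsk
\nin{\bf Theorem D.} {\it Let $M$ be a connected matroid on $E$, with $|E|\ge2$, and let $e_0\in E$. Let $f$ be a monotone submodular function on the subsets of $E$ with $f(\emptyset)=0$ and $f(\{e\})\le1$ for all $e$. Suppose that, for $S\subseteq E-\{e_0\}$, the difference $f(S\cup\{e_0\})-f(S)$ is $0$ if $S$ is in the port of $M$ at $e_0$, and is $1$ otherwise. Then $f$ is the rank function of $M$.}

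\begin{proof}[Proof of Theorem \ref{t:share}]
Take the port of any $M_n$ at any point $e_0$. Choose $a\in\Omega$ uniformly at random. Let $\varphi_{e_0}(a)$ be the secret, and let the other $\varphi_e(a)$ be the shares. The joint entropy of the variables in $S$ is $r(S)\log|X|$, so this is an ideal scheme for the port.

Suppose that no $\delta$ is as required. Then there is a sequence of multilinear schemes in which the largest entropy of a share, divided by the entropy of the secret, has upper limit at most 1. Divide the joint entropy function of each scheme by the entropy of its secret. These functions are bounded, so a subsequence converges. By Theorem D, the limit is the rank function of $M_n$. In a multilinear scheme, the joint entropy of a set of variables is proportional to the dimension of the span of their coordinate functions. Hence $M_n$ is almost multilinear, contrary to Theorem \ref{t:almost}.
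\end{proof}

\section{On the construction}\label{s:con}

In \cite{ANT}, the parallel classes of an affine plane force a certain set to have odd size in every representation of an algebra. One operation is then changed so that it asserts the existence of a fixed-point-free involution on this set. The change is spread over many atoms, and a few generators cannot tell all of them apart. We use no theorem of \cite{ANT}, but our construction has a similar design. The Fano plane fixes the coordinates and the characteristic, and one line is erased. The parity fact is now the following.
\begin{description}
\item[($*$)] In characteristic 2, an identity matrix of odd order is not a sum of matrices of trace zero.
\end{description}
By ($*$), the equations (\ref{e:N}) have no solution in linear forms $N_b$ with $N_b(b)=0$. Lemma \ref{l:hole} is the same computation of a trace, carried out over a ring. Square roots of quadratic forms escape it. A related escape from linearity in characteristic 2, by way of nonabelian 2-groups, underlies \cite{KP}.

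The pigeonhole principle is used twice. In Section \ref{s:small} it plays the same role as in \cite{ANT}. Its second use, in (g4), is what makes the nonlinear representation exact. A correction that is triangular with respect to some flag does not destroy bijectivity. But we cannot make all the gains lower triangular, since the first coordinates would then give a linear representation of $M_n$. In rank 3 it is enough that any three gains have a common invariant subspace $X_j$. The relations (R1) and (R2) move the entry $E_{10,1}$ towards the diagonal in steps small enough for this.

Some other ingredients are traditional. Matroids of gain graphs go back to Dowling \cite{Do} and Zaslavsky \cite{Za}. Their multilinear representations are used in \cite{PZ,BBPT}, and group presentations are encoded in matroids of rank 3 in \cite{KY}, where approximation in rank is also studied. Deriving one incidence from others by gluing Menelaus triangles is the method of \cite{RG,FP}.

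The class of multilinear matroids is closed under duality, so a positive answer to Problem C would have shown that the class of entropic matroids is closed under duality, too. Our results do not settle the latter question, for which see \cite{Cs}. They do provide test cases.

\begin{problem}
Are the duals of the matroids $M_n$ entropic?
\end{problem}

Lemma \ref{l:root} depends on the characteristic being 2.

\begin{problem}
Is there a non-multilinear matroid that has a partition representation with $|X|$ odd?
\end{problem}

\end{document}
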